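# CANTOR'S UNIQUENESS THEOREM AND REARRANGEMENTS OF SMALL DISPLACEMENT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in the power scale, how far the terms of a trigonometric series can be moved before Cantor's uniqueness theorem fails. The theorem holds for every permutation with $\sigma(n)=n+O(n^\alpha)$, $\alpha<1$, even with a countable exceptional set. It fails for a permutation with $\sigma(n)=n+O(n/\log^c n)$, $c>0$. Thus the critical exponent in the problem of Stechkin and Ul'yanov is $1$.

## §1. Introduction

S. B. Stechkin and P. L. Ul'yanov [SU] asked whether Cantor's uniqueness theorem survives a change in the order of the terms. We study how the answer depends on the distance by which the terms are moved.

Let $\mathbb T=\mathbb R/\mathbb Z$ and $e(x)=e^{2\pi ix}$. For a permutation $\sigma$ of $\mathbb N$, consider the series
$$a_0+\sum_{n=1}^\infty A_{\sigma(n)}(x),\qquad A_k(x)=a_k\cos2\pi kx+b_k\sin2\pi kx.\tag1$$
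For the natural order, Cantor's theorem says that a series converging to zero everywhere has zero coefficients. More generally, a series converging outside a countable set to a bounded function is the Fourier series of that function [Z, chapter 9].

These results carry over at once when $\sigma(n)-n$ is bounded, since the terms tend to zero. Plotnikov [P] proved a strengthened form of the Stechkin–Ul'yanov conjecture for a special class of rearrangements. In the related problem of convergence along a subsequence of the natural partial sums, Kozma and Olevskiĭ [KO] found a counterexample with coefficients tending to zero, and showed that the subsequence must be very sparse.

We prove the following results.

**Theorem 1.** *Let $0<\alpha<1$ and $\sigma(n)=n+O(n^\alpha)$. If the series (1) converges outside a countable set to a bounded function $f$, then its coefficients are the Fourier coefficients of $f$.*

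**Theorem 2.** *There exist $c>0$, a permutation with*
$$\sigma(n)=n+O\left(\frac n{\log^c n}\right),$$
*and a real series (1) with $a_0\ne0$ which converges to zero at every point.*

**Corollary.** *Cantor's theorem holds for all permutations with $\sigma(n)=n+O(n^\alpha)$ if and only if $\alpha<1$.*

The theorems leave undecided the displacements that exceed every $n^\alpha$, $\alpha<1$, but are of smaller order than $n/\log^c n$.

Theorem 1 combines the classical use of the Riemann function and Baire's theorem with interpolation at several points. For Theorem 2 we first construct, in §3, a series in which each frequency occurs five times. In §4 we move the five copies to disjoint sets of residue classes.

As in [KO], we make partial sums small on the support of a singular distribution, and we use Menshov's device of multiplying by a dilated function with small coefficients. Splitting frequencies into residue classes was applied to rearrangements by Konyagin [K]. The interpolation of a power in Lemma 3 is the standard argument behind Turán's power sum inequality.

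The letter $C$ stands for positive constants that may change from line to line. We write $|E|$ for the measure of a set $E\subset\mathbb T$ and for the cardinality of a set $E$ of integers.

## §2. Proof of Theorem 1

We may assume that the series is real and that $a_0=0$. Put
$$u_n=A_{\sigma(n)},\qquad P_m=\sum_{n\le m}u_n,\qquad P^*=\sup_m|P_m|.$$
By the Cantor–Lebesgue theorem the coefficients tend to zero. Hence $P_m$ converges to a distribution $S$. We have to show that $S=f$.

Fix a real even $C^\infty$ function $\lambda$ supported in $[-1,1]$, with $\lambda(0)=1$. Write $\lambda(y)=\int\kappa(u)e^{iyu}\,du$ and $\kappa_h(u)=h^{-1}\kappa(u/h)$. Let
$$V_h=S*\kappa_h=\sum_n\lambda(2\pi\sigma(n)h)u_n,\qquad D=\lceil2/(1-\alpha)\rceil.$$

**Lemma 1.** *Let $R\ge1$, $\eta>0$ and $0<h<1$. Suppose that $x_1,\dots,x_{2D}$ satisfy $|x_j-x|\le Rh$, and $\eta h\le|x_i-x_j|\le h$ for $i\ne j$. Then*
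$$|V_h(x)|\le C\Big(\max_jP^*(x_j)+h\Big),$$
*where $C$ depends only on $R,\eta,\alpha,\sigma$ and an upper bound for the coefficients.*

*Proof.* Put $\xi_j=(x_j-x)/h$. For $0\le\tau\le2$ we seek numbers $w_j(\tau)$ such that
$$\Phi_\tau(y)=\lambda(y)-\sum_{j=1}^{2D}w_j(\tau)e^{iy\xi_j}$$
vanishes to order $D$ at $\tau$ and at $-\tau$, or to order $2D$ at $0$ if $\tau=0$. Written with divided differences, this is a square linear system depending smoothly on $\tau$ and the $\xi_j$.

Suppose that its matrix is singular, and let $L=d^2/d\xi^2+\tau^2$. A linear relation between the rows gives a nonzero solution of $L^Dv=0$ vanishing at all the $\xi_j$. We may take $v$ real. The $\xi_j$ lie in an interval of length $1$. If $\xi_0$ is its midpoint, then $g(\xi)=\cos\tau(\xi-\xi_0)$ is positive on it, and
$$Lv=g^{-1}\big(g^2(v/g)'\big)'.$$
By Rolle's theorem each application of $L$ loses at most two zeros. So the last nonzero function among $v,Lv,\dots,L^{D-1}v$ has two zeros in this interval and is annihilated by $L$. This is impossible for $\tau\le2$.

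The system is therefore uniquely solvable. By compactness, the $w_j$ and their derivatives are uniformly bounded. They vanish on $[1,2]$, and we extend them by zero to $\tau>2$. Taylor's formula gives
$$|\Phi_\tau(\pm y)|\le C|y-\tau|^D\qquad(y,\tau\ge0).$$
Taking $y=2\pi\sigma(n)h$ and $\tau=2\pi nh$, we obtain
$$\Big|\lambda(2\pi\sigma(n)h)u_n(x)-\sum_jw_j(2\pi nh)u_n(x_j)\Big|\le C(hn^\alpha)^D.$$
The left side vanishes for $n>C/h$, so these errors have sum $O(h^{(1-\alpha)D-1})=O(h)$. Finally, $|\sum_nw_j(2\pi nh)u_n(x_j)|\le CP^*(x_j)$ by partial summation. Lemma 1 is proved.

Suppose that $K=\operatorname{supp}(S-f)$ is not empty. The coefficients of $S-f$ tend to zero, and this property is preserved under multiplication by $C^\infty$ functions. Hence $K$ has no isolated points. By Baire's theorem there is an open interval $I$ meeting $K$ such that $P^*$ is bounded on $K\cap I$.

The set $K\cap I$ contains no interval, since on such an interval bounded convergence would give $S=f$. So we may shrink $I$ and assume that its endpoints are not in $K$.

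Let $F$ be a continuous function on $\mathbb R$ with $F''=S-f$, and let $G=F'$ in the sense of distributions. Then $G$ is the sum of a periodic $L^2$ function and a Lipschitz function, and it is locally constant outside $K$. Put $\beta=1-\alpha$.

*Step 1: $G$ satisfies a Hölder condition of order $\beta$ on $I$.* Let $\psi(u)=(\sin\pi u/\pi u)^2$. For $y\in K\cap I$ and $0<h<1$,
$$\frac{F(y+h)+F(y-h)-2F(y)}{h^2}=\sum_n\psi(\sigma(n)h)u_n(y)+O(1).$$
We have $|\psi'(u)|\le C(1+u)^{-2}$ for $u\ge0$. Thus $\sum\psi(nh)u_n(y)=O(1)$ by partial summation. Replacing $n$ by $\sigma(n)$ in the argument of $\psi$ changes the sum by at most
$$C\sum_nhn^\alpha(1+nh)^{-2}\le Ch^{-\alpha}.$$
Therefore
$$|F(y+h)+F(y-h)-2F(y)|\le Ch^{1+\beta}.\tag2$$

Let $[a,b]\subset I$, and suppose that the maximal deviation $\Delta$ of $F$ from its chord on $[a,b]$ is positive. The leftmost point $y$ at which it is attained belongs to $K$, because $F$ is locally linear elsewhere. For $h=\min(y-a,b-y)$ the left side of (2) is at least $\Delta$. So $\Delta\le C(b-a)^{1+\beta}$.

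It follows that the slopes of the chords over intervals $J'\subset J\subset I$ with $|J'|\ge|J|/2$ differ by $O(|J|^\beta)$. Repeated halving proves the assertion.

*Step 2: $G$ is Lipschitz on $I$.* Let $\Omega$ be the modulus of continuity of $G$ on $I$. Fix a closed interval $I'\subset I$ containing $K\cap I$ in its interior. Since $\kappa$ decreases rapidly, on $I'$ we have
$$|G-G*\kappa_h|\le C_0\Omega(h)+Ch,\qquad(G*\kappa_h)'=V_h+O(1),\tag3$$
where $C_0=\int|\kappa(u)|(1+|u|)\,du$. Choose an integer $R$, and then $\eta\in(0,1)$, so that
$$2C_0R^{-\beta}\le\tfrac12,\qquad 2DR\eta^\beta\le\tfrac12.$$

Let $\delta$ be small, and let $J\subset I$ be a closed interval of length at most $\delta$. If $J$ misses $K$, then $G$ is constant on $J$. Otherwise $J\subset I'$, and we split $J$ into $R$ pieces of length at most $h=\delta/R$.

Suppose that some piece contains $2D$ points of $K$ at mutual distances at least $\eta h$. Then $|V_h|\le C$ on $J$ by Lemma 1. By (3), the oscillation of $G$ on $J$ is at most $C\delta+2C_0\Omega(h)$.

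If there is no such piece, then $K\cap J$ is covered by at most $2DR$ subintervals of length at most $\eta h$. The oscillation is then at most $2DR\,\Omega(\eta h)$.

Put $\omega(\delta)=\delta^{-\beta}\Omega(\delta)$. The two cases give
$$\omega(\delta)\le C\delta^{1-\beta}+\tfrac12\max\{\omega(\delta/R),\,\omega(\eta\delta/R)\}.$$
By Step 1, $\omega$ is bounded. Iteration yields $\omega(\delta)\le2C\delta^{1-\beta}$, that is, $\Omega(\delta)\le2C\delta$.

*Step 3: $S=f$ on $I$.* By Step 2, $S-f$ coincides on $I$ with a bounded function $g$. Suppose that $g\ne0$ on a set of positive measure. By Egorov's theorem, $P_m\to f$ uniformly on a subset $E$ of this set with $|E|>0$. Take $x\in E$ which is a density point of $E$ and a Lebesgue point of $f+g$. Then $V_h(x)\to f(x)+g(x)$ as $h\to0$.

For small $h$ there are points $x_j\in E$ satisfying the conditions of Lemma 1 with $R=1$ and $\eta=1/(4D)$. Apply the lemma to the series with its first $m$ terms replaced by zeros, and let $h\to0$. We get
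$$|f(x)+g(x)-P_m(x)|\le C\sup_{l>m}\,\sup_E|P_l-P_m|.$$
Letting $m\to\infty$ gives $g(x)=0$, a contradiction.

Thus $S=f$ on $I$, although $I$ meets $K$. This contradiction proves Theorem 1.

## §3. A series with repeated frequencies

For a distribution $X$ on $\mathbb T$ put
$$\|X\|_A=\sum_k|\hat X(k)|,\qquad\|X\|_{PM}=\sup_k|\hat X(k)|.$$
For a set $E$ of nonnegative integers let
$$\Pi_EX=\sum_{|k|\in E}\hat X(k)e(kx),\qquad S_n=\Pi_{[0,n]}.$$
For $k\ge0$, let $d_E(k)$ be the least value of $|k-l|$ over the $l\ge0$ such that exactly one of $k,l$ lies in $E$. We measure the size of $\hat X$ near the boundary of $E$ by
$$b(X,E)=\sum_k|\hat X(k)|\exp\big(-d_E(|k|)^{1/3}\big).$$
If $E$ is a union of $r$ intervals, then $b(X,E)\le Cr\|X\|_{PM}$.

**Proposition.** *There exist $c>0$, a compact set $K$ with $|K-K|=0$, and a probability measure $\rho=X_1+\dots+X_5$ on $K$, where the $X_i$ are real distributions with coefficients tending to zero. Moreover, there are finite sets $E_i(\tau)$, $1\le i\le5$, $\tau\in\mathbb N$, with the following properties.*

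(a) *Passing from $\tau$ to $\tau+1$ adds one element to one of the five sets. The set $E_3(\tau)$ is always an interval.*

(b) *For some integers $N=N(\tau)\to\infty$, we have $[0,N]\subset E_i(\tau)\subset[0,N+CN/\log^cN]$ for all $i$.*

(c) *$b(X_i,E_i(\tau))\to0$ for each $i$.*

(d) *$\sum_{i=1}^5\Pi_{E_i(\tau)}X_i\to0$ on $K$.*

We need two lemmas. Throughout this section $N$ is a sufficiently large integer and
$$t=\lfloor\log_2N\rfloor,\quad M=\lceil\exp(\log^2t)\rceil,\quad p=2^{t-\lceil20\log_2t\rceil},\quad\delta=2^{2-t-t/\log t}.$$
Thus $N/p\asymp t^{20}$. The number $M$ grows faster than any power of $t$, but $M=N^{o(1)}$.

**Lemma 2.** *There exist a probability measure $\rho$ with support $K$ and $\hat\rho(k)\to0$, a number $s\in(0,1)$ and a positive integer $C_1$ such that, for all large $N$:*

(i) *$K$ contains a $2^{-9t}$-net of at most $M$ points;*

(ii) *at most $2NM^{-10}$ integers $k\in[0,N]$ satisfy $|\hat\rho(k)|>M^{-s}$;*

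(iii) *$K+p^{-1}\mathbb Z$ lies within distance $\delta$ of a $1/p$-periodic set $Y\subset\mathbb R$ having $O(t^3)$ points per period and at most $C_1$ points in any interval of length $t^6/N$.*

*Proof.* We take $\rho=\rho_1*\rho_2$. Let $i_l=\lfloor e^{\sqrt l}\rfloor$, and let $\rho_1$ be the distribution of $\sum_l\epsilon_l2^{-i_l}$, where the $\epsilon_l$ are independent fair bits. The number of $l$ with $i_l\le t$ is $r(t)=\log^2t+O(1)$.

To define $\rho_2$, put $\ell(i)=\lfloor3\log_2i\rfloor$. Choose independent fair bits $\xi(i,v)$ for $i\ge1$ and $v\in\{0,1\}^{\ell(i)}$. Let $\rho_2$ be the image of the uniform measure on $\{0,1\}^{\mathbb N}$ under the map
$$x(\omega)=\sum_{i\ge1}\xi(i,\omega_1\dots\omega_{\ell(i)})2^{-i}.$$
We show that almost every choice of the $\xi(i,v)$ works.

Let $2^t\le k<2^{t+1}$ and $t'=\lfloor t/2\rfloor$. Condition on the bits with $i\le t'$, and group the $\omega$ by their prefixes of length $\ell(t')$. Then $\hat\rho_2(k)$ is an average of at least $t'^3/2$ independent variables of modulus at most $1$. Each has expectation of modulus at most $2^{t'}/k\le2^{-t/2}$. By Hoeffding's inequality,
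$$\mathbb P\big(|\hat\rho_2(k)|>t^{-1/2}+2^{-t/2}\big)\le4\exp(-t^2/C).$$
These bounds are summable over $k$. Hence $\hat\rho_2(k)\to0$ almost surely.

Truncate both binary expansions at the place $10t$. This covers $K$ by at most $2^{r(10t)}(10t)^3\le M$ intervals of length $2^{1-10t}$, which proves (i).

For (ii), fix an integer $A\ge e^{24}$. The mean value of $\cos^{2A}$ is at most $A^{-1/2}\le e^{-12}$. Choose $l_0$ so that $2^{i_l-i_{l-1}}>A$ for $l>l_0$. We have
$$|\hat\rho(k)|^{2A}\le\prod_{l_0<l\le r(t)}\cos^{2A}(\pi k2^{-i_l}).$$
A finite sum $\sum_{l>l_0}j_l2^{-i_l}$ with integers $|j_l|\le A$ is an integer only if all the $j_l$ vanish. Expanding the product in exponentials, we see that its average over $0\le k<2^{t+1}$ is at most $e^{-12(r(t)-l_0)}\le M^{-11}$. This gives (ii) with $s=1/(2A)$.

To obtain $Y$, truncate the expansion for $\rho_1$ at the place $t+t/\log t$ and the expansion for $\rho_2$ at the place $2t$. Take all sums of the truncations, and add $p^{-1}\mathbb Z$. Only $O(1)$ of the $i_l$ lie between $\log_2p$ and $t+t/\log t$, so the first summand takes $O(1)$ values modulo $1/p$. The second is indexed by $O(t^3)$ words of length $\ell(2t)$.

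If two such words have different prefixes of length $\ell(t')$, the difference of the corresponding numbers is uniformly distributed over the multiples of $2^{-2t}$ modulo $1/p$. It lies within $t^62^{-t}$ of a given point with probability $O(t^{-14})$. There are $O(t^6)$ pairs to consider. By the Borel–Cantelli lemma, for all large $t$ the points of $Y$ in any interval of length $t^6/N$ come from a single prefix. That prefix has $2^{\ell(2t)-\ell(t')}=O(1)$ extensions. Lemma 2 is proved.

By (i), $|K-K|=0$. Put
$$c=s/(40C_1),\qquad\varepsilon=t^{-c},\qquad B=\mathbb Z\cap[N+\varepsilon N/4,\ N+3\varepsilon N/4].$$

**Lemma 3.** *Let $0\le k\le2N$. The inequality $|g(x)-e(kx)|\le N^{-7}$ on $K$ is satisfied by a trigonometric polynomial $g$ of each of the following kinds:*

(i) *$g$ has spectrum in $B\cap(k+p\mathbb Z)$, and $\|g\|_A\le t^9M^{s/2}$;*

(ii) *$g$ has at most $2M+1$ frequencies, all in $B\setminus\mathcal F$, and $\|g\|_A\le2M^2$. Here $\mathcal F$ is any prescribed set with $|\mathcal F|\le N/(2M^2)$.*

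*Proof.* Divide $Y$ into groups by cutting at every gap longer than $t^5/N$. By Lemma 2(iii), each group $G$ has at most $C_1$ points. Put
$$\xi=N+\varepsilon N/2,\quad d=\lceil10\log t\rceil,\quad D=C_1d,\quad n=\lceil20D/\varepsilon\rceil,\quad\theta=(k-\xi)/n.$$
Then $|\theta|D\le\varepsilon N/10$.

Choose nodes $z_1,\dots,z_D$ among the numbers $e(\theta y)$, $y\in G$, using each at least $d$ times. Let $P_G$ be the Hermite interpolant of $z^n$ at these nodes. A divided difference of $z^n$ of order $r$ at unimodular nodes has modulus at most $\binom nr$. Newton's formula therefore gives, for $|z|=1$,
$$|P_G(z)|\le\sum_{r\le D}\binom nr2^r\le(2en/D)^D\le M^{s/2},$$
$$|z^n-P_G(z)|\le\binom nD\prod_{r=1}^D|z-z_r|.$$
The bound $M^{s/2}$ follows from the choice of $c$.

If $|x-y|\le\delta$, then $|e(\theta x)-e(\theta y)|\le2^{-t/\log t}$. Hence the function
$$u_G(x)=e(\xi x)P_G(e(\theta x))$$
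is bounded by $M^{s/2}$ on $\mathbb R$, and within distance $\delta$ of $G$ it differs from $e(kx)$ by at most $N^{-9}$.

Fix a kernel of integral $1$ and size $O(\exp(-|x|^{1/2}/C))$ whose Fourier transform is supported in $[-1,1]$. The inverse transform of a Gevrey bump function will do. Rescale it to have spectrum in $[-\varepsilon N/10,\varepsilon N/10]$, keeping its integral. Convolve it with the indicator of the $t^4/N$-neighbourhood of the convex hull of $G$.

The resulting function $\varphi_G$ has $\|\varphi_G\|_1\le Ct^5/N$. Within distance $\delta$ of $G$ it differs from $1$ by at most $N^{-20}$. At distance $\Delta\ge t^5/(2N)$ from the convex hull, its modulus is at most $N^{-20}(N\Delta)^{-2}$.

Let $q=p$ or $q=1$. Form the sum $g_0=\sum u_G\varphi_G$ over representatives, modulo $1/q$, of the groups that come within $\delta$ of $K+q^{-1}\mathbb Z$. There are $O(t^3)$ summands if $q=p$, and at most $M$ if $q=1$. Set
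$$g(x)=\sum_{a\in\mathbb Z}e(-ka/q)\,g_0(x+a/q).$$
For $x\in K$, exactly one pair $(a,G)$ has $x+a/q$ within $\delta$ of $G$. The estimates above then give $|g(x)-e(kx)|\le N^{-8}$ on $K$.

By Poisson summation, $g$ has spectrum in $B\cap(k+q\mathbb Z)$, and $\|g\|_{PM}\le q\|g_0\|_1$. For $q=p$ this proves (i).

For $q=1$ we have $\|g\|_{PM}\le M^2/N$. So $\|g\|_A\le M^2$, and the part of $g$ with frequencies in $\mathcal F$ has $A$-norm at most $1/2$. Replace each exponential in this part by its own approximation with $q=1$, and repeat indefinitely. The limit has spectrum in $B\setminus\mathcal F$, $A$-norm at most $2M^2$, and error at most $2N^{-8}$ on $K$.

The restriction of the limit to the net of Lemma 2(i) is a convex combination of restrictions of the functions $2M^2\zeta e(lx)$, where $|\zeta|=1$ and $l\in B\setminus\mathcal F$. By Carathéodory's theorem, $2M+1$ of them suffice. Passing from the net back to $K$ costs $O(NM^22^{-9t})$. This proves (ii), and Lemma 3 is proved.

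*Proof of the Proposition.* Take $N_1$ large, and put
$$N_{m+1}=N_m+\lceil\varepsilon_mN_m\rceil,\qquad I_m=(N_m,N_{m+1}].$$
A subscript $m$ marks the parameters corresponding to $N=N_m$, and we omit it when $m$ is fixed. Note that $p_m$ divides $p_{m+1}$ and that $M_m\le M_{m+1}\le2M_m$.

Write $\rho=\operatorname{Re}\sum_{k\ge0}\gamma_ke(kx)$, where $\gamma_0=1$ and $\gamma_k=2\hat\rho(k)$ for $k>0$. Call $k\in[0,N_m]$ *$m$-heavy* if $|\hat\rho(k)|>M_m^{-s}$, and *$m$-light* otherwise. An $m$-heavy number is also $(m+1)$-heavy.

For $m$-light $k$, let $g_{k,m}$ be given by Lemma 3(i). For $m$-heavy $k$, let $g_{k,m}$ be the average of $M^3$ polynomials given by Lemma 3(ii). We choose the latter polynomials successively for all $m$-heavy $k$, each time forbidding the integers within $2M$ of the frequencies of those already chosen. This is possible because
$$2NM^{-10}\cdot M^3(2M+1)(4M+1)\le N/(2M^2).$$

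The integers within $M$ of the spectrum of one such polynomial form its *cell*. The cells are disjoint subsets of $I_m$. The part of $\gamma_kg_{k,m}$ in one cell has $A$-norm at most $2|\gamma_k|/M$, and on $K$ it equals $M^{-3}\gamma_k(e(kx)+O(N^{-7}))$.

Put
$$\Phi_m=\operatorname{Re}\sum_{k\ m\text{-light}}\gamma_kg_{k,m},\qquad\Psi_m=\operatorname{Re}\sum_{k\ m\text{-heavy}}\gamma_kg_{k,m}.$$
Let $X_3$ be the sum of $\operatorname{Re}\gamma_ke(kx)$ over all $m$ and all $(m+1)$-heavy $k\in I_m$. Define
$$X_1=\rho-X_3+\sum_m\Phi_m,\qquad X_2=-\sum_m\Phi_m,\qquad X_4=\sum_m\Psi_m,\qquad X_5=-X_4.$$
Their sum is $\rho$. A residue class modulo $p$ contains $O(t^{20})$ integers in $[0,2N]$. So on $I_m$ the coefficients of $X_1$ and $X_2$ are $O(t^{29}M^{-s/2})$. Those of $X_4$ and $X_5$ are $O(1/M)$. Thus the coefficients of every $X_i$ tend to zero.

We enlarge the sets $E_i$ in rounds, always one element at a time. At the start of round $m$,
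$$E_1=E_3=E_4=[0,N_m],\qquad E_2=E_5=[0,N_{m+1}].$$
The sum in (d) is then $S_{N_m}\rho-\Phi_m-\Psi_m$, which is $O(N^{-6})$ on $K$.

For each $k\le N_{m+1}$ the round adds the real parts of two terms. The *first term* is $\gamma_kg_{k,m}$ if $k\le N_m$, and $\gamma_ke(kx)$ if $k\in I_m$. The *second term* is $-\gamma_kg_{k,m+1}$. Their sum is $O(N^{-7})$ on $K$. Hence completed pairs contribute $O(N^{-6})$ in total, and only unfinished pairs need to be estimated.

Call $k$ *ordinary* if its first term belongs to $X_1$. Then $|\gamma_k|\le2M^{-s}$. All other $k$ are $(m+1)$-heavy. The round has three parts.

1. For $a=0,\dots,p-1$ in turn, add $I_m\cap(a+p\mathbb Z)$ to $E_1$ and $I_{m+1}\cap(a+p\mathbb Z)$ to $E_2$. Then add to $E_5$, cell by cell, the cells of the second terms of the ordinary $(m+1)$-heavy $k\equiv a\pmod p$. This adds exactly the two terms of every ordinary $k\equiv a\pmod p$. Throughout, unfinished pairs contribute $O(t^{29}M^{-s/2})$ on $K$.

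2. Take the remaining $k$ in increasing order. If $k\le N_m$, add the cells of the first term to $E_4$ and those of the second term to $E_5$. Interleave them so that the proportions of the two lists already used differ by at most $M^{-3}$. The unfinished pair then contributes $O(1/M)$ on $K$. If $k\in I_m$, extend $E_3$ in increasing order to $[0,k]$, and then add the cells of the second term to $E_5$. The contribution is $O(|\gamma_k|)=o(1)$.

3. Fill up $E_3$, $E_4$ and $E_5$ in increasing order to their values at the start of the next round. The corresponding coefficients are zero.

This proves (a) and (d). Property (b) holds with $N(\tau)=N_m$.

It remains to check (c). Frequencies outside $I_{m-1}\cup\dots\cup I_{m+2}$ contribute $o(1)$, since they are at distance at least $\varepsilon N/2$ from the boundary of $E_i$.

The sets $E_1$ and $E_2$ are always unions of $O(t^{20})$ intervals. So for $i=1,2$ the remaining frequencies contribute $O(t^{49}M^{-s/2})$. The set $E_3$ is one interval, and $\hat X_3(k)\to0$.

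For $i=4,5$, at most one cell is partly included in $E_i$, and it contributes $O(1/M)$. Every other frequency $k$ of $X_i$ has $d_{E_i}(|k|)\ge M$, and $N\exp(-M^{1/3})\to0$. The Proposition is proved.

## §4. Proof of Theorem 2

In this section a function $w$ is called *smooth* if it is real and $\sum|\hat w(k)|\exp(C|k|^{1/3})<\infty$ for every $C$. This class is an algebra, and it is invariant under translations and integer dilations. It contains the real Gevrey functions of order $2$, and hence cutoff functions and partitions of unity.

By an *operator* we mean a finite sum
$$Wf(x)=\sum_aw_a(x)f(x-y_a)$$
with smooth *weights* $w_a$. Operators are closed under composition, and they are bounded in the norms $A$ and $PM$.

If exactly one of $|k|$, $|k+l|$ lies in $E$, then $|l|\ge d_E(|k|)$. Multiplying out the Fourier series, we get
$$\|\Pi_EWX-W\Pi_EX\|_A\le C_W\,b(X,E).\tag4$$
In particular,
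$$\|S_nW\rho-WS_n\rho\|_A\to0.\tag5$$
Suppose that $X$ is supported in a compact subset $Z$ of an open set $V$. Applying (4) to a cutoff equal to $1$ near $Z$ and supported in $V$, we obtain
$$|S_nX(x)|\le C(Z,V)\|X\|_{PM}\qquad(x\notin V,\ n\ge0).\tag6$$

**Lemma 4.** *Let $O$ be a finite union of open arcs with $|O|<1/40$. There exist an integer $q$, a partition of the nonnegative integers into sets $\Gamma_0,\dots,\Gamma_5$, and operators $T_0,\dots,T_5$ with translations in $q^{-1}\mathbb Z$, such that for every smooth $f$*
$$T_if=f\ \text{ on }O,\qquad\Pi_{\Gamma_i}T_if=T_if.$$

*Proof.* Take $q$ large, and take a smooth partition of unity whose members $\varphi$ are supported in arcs $J_\varphi$ of length $1/q$. Let $\mathcal B_\varphi$ be the set of nonzero residues $b$ modulo $q$ for which $J_\varphi+b/q$ meets $O$. Then $|\mathcal B_\varphi|<q/30$. Put $u_i=\lceil(i+1)q/14\rceil$ and
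$$P_{i,\varphi}(a)=\operatorname{Re}\Big(e(u_ia/q)\prod_{b\in\mathcal B_\varphi}\frac{e(a/q)-e(b/q)}{1-e(b/q)}\Big),$$
$$T_if(x)=\sum_\varphi\ \sum_{a\bmod q}P_{i,\varphi}(a)\,(\varphi f)(x-a/q).$$
The function $P_{i,\varphi}$ equals $1$ at $0$ and vanishes on $\mathcal B_\varphi$. Hence $T_if=f$ on $O$.

The frequencies of $T_if$ lie in $\pm[u_i,u_i+q/30]$ modulo $q$. These six symmetric sets are disjoint, and we enlarge one of them to obtain a partition. Lemma 4 is proved.

**Lemma 5.** *For every $\eta>0$ there are points $y_1,\dots,y_R$ such that the sets $K+y_a$ are pairwise disjoint and the measure $\rho'=R^{-1}\sum_a\rho(\cdot-y_a)$ satisfies $\|\rho'-1\|_{PM}\le\eta$. There is also a smooth $h$ with mean $1$, with $\|h-1\|_{PM}\le\eta$, and with support of arbitrarily small measure.*

*Proof.* Choose $R$ so that $|\hat\rho(k)|\le\eta$ for $|k|\ge R$. Take $y_a$ sufficiently close to $a/R$, with $y_a-y_b$ outside the null set $K-K$ for $a\ne b$. To obtain $h$, convolve $\rho'$ with a narrow nonnegative smooth bump of integral $1$. Lemma 5 is proved.

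We build the series by induction. Each use of Lemma 4 creates an error outside the current open set. This error is denoted by $H_{j+1}$ below, and the next step replaces it by a combination of translates of $\rho$.

Put $O_{-1}=O_0=\emptyset$. At the beginning of step $j\ge1$ we have the following data.

- A finite union of open arcs $O_j\supset\overline{O_{j-1}}$, together with $q_j$, $\Gamma_{j,i}$, $T_{j,i}$ from Lemma 4.
- A smooth function $H_j$ supported in $O_j\setminus O_{j-1}$.
- An operator $W_j$ whose weights have pairwise disjoint supports. The union $Z_j$ of these supports satisfies
$$Z_j\subset O_{j-1},\qquad|O_j|+|Z_j+q_j^{-1}\mathbb Z|<1/40.\tag7$$
- An integer $n_j$ with the following property. For all $n>n_j$, $1\le i\le5$ and $\tau$, writing $X=(S_n-S_{n_j})X_i$ and $U=T_{j,i}W_j$, we have
$$\|\Pi_{E_i(\tau)}UX-U\Pi_{E_i(\tau)}X\|_A\le2^{-j},\qquad\|UX-\Pi_{(n_j,n]}UX\|_A\le2^{-j}.\tag8$$

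Once the operators are fixed, (8) holds for every sufficiently large $n_j$. Indeed, property (c) implies that $\sup_\tau b(X_i-S_{n_j}X_i,E_i(\tau))\to0$ as $n_j\to\infty$. Also $b(X,(n_j,n])\le C\|X\|_{PM}$. So (4) gives both inequalities.

We start with a short arc $O_1$, with $W_1=0$ and $n_1=0$, and with a smooth $H_1$ of mean $100$ supported in $O_1$. Step $j$ has three parts.

*Reducing the support of $H_j$.* Take $h$ from Lemma 5 and a positive integer $Q$. Put
$$H'(x)=H_j(x)h(Qx),\qquad F_{j,6}=H'-H_j.$$
For every $Q$ we have $\|F_{j,6}\|_{PM}\le\|H_j\|_A\|h-1\|_{PM}$. By (6) we can choose $h$, independently of $Q$, so that $|S_nF_{j,6}|\le2^{-j}$ outside $O_j\setminus\overline{O_{j-2}}$ for all $n$. We also make $q_j|\operatorname{supp}h|$ smaller than the margin in (7).

For a large $R$ independent of $Q$, and for $Q>R$, the set
$$\Lambda_{j,6}=\{aQ+b:\ 1\le a\le R,\ |b|\le R\}$$
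satisfies $\|F_{j,6}-\Pi_{\Lambda_{j,6}}F_{j,6}\|_A\le2^{-j}$. The coefficients of the functions $UX$ in (8) tend to zero uniformly in $n$. Hence we can fix $Q$ so large that $\min\Lambda_{j,6}>n_j$ and
$$\|\Pi_{\Lambda_{j,6}}UX\|_A\le2^{-j}\tag9$$
for all these functions.

Consider the compact set
$$Y_j=(Z_j\cup\operatorname{supp}H')+q_j^{-1}\mathbb Z.$$
We have $|O_j|+|Y_j|<1/40$. Choose a finite union of open arcs $O_{j+1}\supset\overline{O_j}\cup Y_j$ with $|O_{j+1}|<1/40$, and apply Lemma 4 to it. Put
$$V_j=O_{j+1}\setminus\overline{O_{j-2}}.$$

*Changing the weights.* Multiply each weight $w_a$ of $W_j$ by a cutoff equal to $1$ near $K+y_a$. This gives an operator $W''$ with $W''\rho=W_j\rho$.

Next take points $y'_1,\dots,y'_{R'}$ and the measure $\rho'$ from Lemma 5, with a small $\eta$. Take cutoffs $\chi_a$ with disjoint supports, where $\chi_a=1$ near $K+y'_a$. Put
$$W'f(x)=\frac{H'(x)}{R'}\sum_a\chi_a(x)f(x-y'_a),\qquad W_{j+1}=W'+W''.$$
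Then $W'\rho=H'\rho'$. The weights of $W_{j+1}$ have disjoint supports, since those of $W'$ are supported in $O_j\setminus O_{j-1}$.

We require every cutoff to be supported within $1/j$ of its translate of $K$. Since $|K|=0$, we can also take the supports so small that (7) holds for $j+1$.

For a large $n_{j+1}$ put
$$D'=W'S_{n_{j+1}}\rho-H',\qquad D''=(W''-W_j)S_{n_{j+1}}\rho,\qquad F_{j,0}=T_{j,0}(D'+D'').$$
By (5), as $n_{j+1}\to\infty$,
$$\|D'\|_{PM}\le\eta\|H'\|_A+o(1),\qquad\|D''\|_A\to0,\qquad\|F_{j,0}-S_{n_{j+1}}F_{j,0}\|_A\to0.$$
The function $T_{j,0}D'$ is supported in the compact set $Y_j\setminus O_{j-1}\subset V_j$, which does not depend on $\eta$.

Using (6), we can therefore choose $\eta$ small, then the cutoffs, and then $n_{j+1}>\max\Lambda_{j,6}$ large, so that (8) holds for $j+1$ and
$$\|\Pi_{[0,n_j]\cup\Lambda_{j,6}}F_{j,0}\|_A+\|F_{j,0}-S_{n_{j+1}}F_{j,0}\|_A\le2^{-j},\tag{10}$$
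$$|S_nF_{j,i}(x)|\le2^{-j}\qquad(i=0,6;\ x\notin V_j;\ n\ge0).\tag{11}$$
For $i=6$, inequality (11) was arranged above.

*The new error.* For $1\le i\le5$ put
$$X_{j,i}=(S_{n_{j+1}}-S_{n_j})X_i,\qquad F_{j,i}=T_{j,i}W_jX_{j,i}.$$
Define
$$H_{j+1}=(F_{j,0}-D'-D'')+\sum_{i=1}^5(F_{j,i}-W_jX_{j,i}).$$
This function is smooth and is supported in $Y_j$. By Lemma 4 it vanishes on $O_j$. This completes step $j$.

Since $\sum_iX_i=\rho$, the definitions give
$$\sum_{i=0}^6F_{j,i}=(H_{j+1}+W_{j+1}S_{n_{j+1}}\rho)-(H_j+W_jS_{n_j}\rho).$$
Consequently,
$$H_1+\sum_{j<J}\sum_{i=0}^6F_{j,i}=H_J+W_JS_{n_J}\rho.\tag{12}$$

We now define the series and its order. For $0\le i\le5$ let
$$\Lambda_{j,i}=\big(\Gamma_{j,i}\cap(n_j,n_{j+1}]\big)\setminus\Lambda_{j,6}.$$
The sets $\Lambda_{j,i}$, $j\ge1$, $0\le i\le6$, partition $\mathbb N$. By (8), (9), (10) and the choice of $\Lambda_{j,6}$,
$$\|F_{j,i}-\Pi_{\Lambda_{j,i}}F_{j,i}\|_A\le2^{1-j}.\tag{13}$$
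So the sum
$$\Sigma=H_1+\sum_{j,i}F_{j,i}$$
converges absolutely in each coefficient and defines a real trigonometric series. By (13), its constant term is at least $100-14>0$.

Put $E_0(\tau)=E_6(\tau)=E_3(\tau)$ and
$$E(\tau)=\{0\}\cup\bigcup_{j,i}\big(\Lambda_{j,i}\cap E_i(\tau)\big).$$
These sets grow by at most one element at a time, and they satisfy the inclusions in (b). Let $\sigma$ list the positive integers in the order of their appearance, beginning with those in $E(1)$.

Apply (b) just before and just after $\sigma(n)$ appears. This gives $\sigma(n)=n+O(n/\log^cn)$. All but finitely many of the rearranged partial sums have the form $\Pi_{E(\tau)}\Sigma$. It remains to prove that $\Pi_{E(\tau)}\Sigma(x)\to0$ for every $x$.

The sets $E(\tau)$ and $E_i(\tau)$ agree on $\Lambda_{j,i}$. By (13) and (8), as $\tau\to\infty$,
$$\Pi_{E(\tau)}\Sigma=H_1+\sum_j\Big(\Pi_{E_3(\tau)}(F_{j,0}+F_{j,6})+\sum_{i=1}^5T_{j,i}W_j\Pi_{E_i(\tau)}X_{j,i}\Big)+o(1).\tag{14}$$
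Indeed, the error in the $j$th term is $O(2^{-j})$ uniformly in $\tau$, and it tends to zero for each fixed $j$.

Fix $x$. We claim that there exist $J$, a number $w$ and a point $y\in K$ such that, for all $j\ge J$, $1\le i\le5$ and smooth $f$,
$$x\notin V_j,\qquad H_j(x)=F_{j,0}(x)=F_{j,6}(x)=0,\qquad T_{j,i}W_jf(x)=W_jf(x)=wf(y).\tag{15}$$
If $x$ belongs to none of the $O_j$, this holds with $w=0$.

Suppose that $x\in O_l$. For $j\ge l+2$ we have $x\notin V_j$, and $T_{j,i}$ acts as the identity at $x$. Moreover, $H_j$, $H'$ and the weights of $W'$ vanish at $x$.

At most one of the older weights is nonzero at $x$. If $x$ belongs to its translate $K+y_a$, then the value of this weight at $x$ never changes, and we take $y=x-y_a$. Otherwise the shrinking cutoffs eventually make it zero. In both cases $W_jf(x)$ is eventually independent of $j$, and then $(D'+D'')(x)=0$. This proves (15).

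Now let $\tau\to\infty$ in (14). By (12) and (15), $H_1(x)$ together with the terms with $j<J$ tends to $wS_{n_J}\rho(y)$.

The terms containing $F_{j,0}$ and $F_{j,6}$ with $j\ge J$ have sum tending to zero. This follows from (11), (15) and dominated convergence, because $E_3(\tau)$ is an interval.

For large $\tau$, the sum of the remaining terms is
$$w\sum_{i=1}^5\Pi_{E_i(\tau)}X_i(y)-wS_{n_J}\rho(y).$$
By property (d) it tends to $-wS_{n_J}\rho(y)$. Hence $\Pi_{E(\tau)}\Sigma(x)\to0$, and Theorem 2 is proved.
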